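\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main1}{Main Theorem 1}
\newtheorem*{main2}{Main Theorem 2}
\newtheorem*{main3}{Main Theorem 3}
\newtheorem*{hypa}{Hypothesis $\mathscr{A}(P)$}
\newtheorem*{hypb}{Hypothesis $\mathscr{B}(P)$}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}

\title{On the root numbers of elliptic curves ordered by height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Chowla's conjecture for fixed polynomials in two variables implies that exactly half of all elliptic curves over $\Q$, ordered by naive height, have root number $-1$. We also prove, with no hypothesis, that the correlations of all orders of these root numbers vanish along a natural set of affine substitutions if and only if the same is true of the Liouville function of the discriminant. The obstacle is a Jacobi symbol of variable modulus, which does not arise in one-parameter families. Our method applies to weighted homogeneous two-parameter families in general. It gives equidistribution unconditionally for the curves with torsion group $\Z/2\Z$, $\Z/3\Z$, $\Z/4\Z$ or $(\Z/2\Z)^2$, ordered by naive height.
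\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We begin with an informal account. The exact statements are in \S\ref{subs:main}.

\subsection{Summary of results}
Every elliptic curve over $\Q$ is isomorphic to exactly one curve
\[E_{a,b}: y^2=x^3+ax+b,\qquad a,b\in\Z,\qquad D(a,b)=4a^3+27b^2\ne0,\]
for which $(a,b)$ is \emph{minimal}, meaning that no prime $p$ satisfies both $p^4\mid a$ and $p^6\mid b$. Its \emph{naive height} is $\max(4|a|^3,27b^2)$. Let $W(E)=\pm1$ be the root number of $E$. It is conjectured that each sign occurs half of the time when curves are ordered by height. This is the reason for expecting ranks $0$ and $1$ to be equally frequent.

Helfgott \cite{He} treated the corresponding problem for one-parameter families with multiplicative reduction. He deduced equidistribution from the square-free sieve conjecture and from Chowla's conjecture, which predicts that the Liouville function $\lambda$ averages to zero on the values of a polynomial that is not a constant times a square. He left the family of all elliptic curves open \cite[App.~C]{He}. As far as we know, its root numbers have not been shown to be equidistributed even under Chowla's conjecture.

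We prove that Chowla's conjecture does suffice. We need it only for the polynomials
\[(4a^3+27p^2b^2)(4a^3+27q^2b^2),\qquad p\neq q\ \text{primes},\]
one at a time, with no rate of convergence and no uniformity in $p$ and $q$. No square-free hypothesis is required. Combined with work of Bhargava and Shankar, this shows that Chowla's conjecture bounds the average rank by $3/4$.

We go on to prove that the array $W(E_{a,b})$ behaves like a sequence of fair coin tosses, in a strong sense, exactly when the array $\lambda(D(a,b))$ does. Thus, under Chowla's conjecture, each of the $2^k$ possible sign patterns occurs with frequency $2^{-k}$ among the root numbers of $k$ given translates $E_{a+i,b+r}$.

We have not proved the equidistribution conjecture itself: the cases of Chowla's conjecture that it calls for are open. For certain other two-parameter families the necessary cases are known. The root number averages to zero unconditionally in each of the following.
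\begin{center}
\begin{tabular}{ll}
$y^2=x^3+sx^2+tx$ & (a point of order $2$)\\
$y^2+sxy+ty=x^3$ & (a point of order $3$)\\
$y^2+sxy+sty=x^3+tx^2$ & (a point of order $4$)\\
$y^2=x(x+s)(x+t)$ & (full $2$-torsion)\\
$y^2=x^3+stx+st^2$ & (all curves with $j\ne0,1728$).
\end{tabular}
\end{center}
In the first four families the curves are ordered by naive height. In the last they are not.

\subsection{The crux of the problem}\label{subs:crux}
Suppose that $D=D(a,b)$ is square-free. A prime $p\geq 5$ dividing $D$ contributes $-(6b/p)$ to the root number. Up to a factor that depends only on signs and congruence conditions, quadratic reciprocity turns the product of these contributions into
\begin{equation}\label{eq:informal}
\lambda(D(a,b))\cdot\left(\frac ba\right).
\end{equation}
For a one-parameter family, a key step in \cite{He} is to show that all Jacobi symbols of variable modulus cancel. Here one survives. It is therefore not enough to know that $\lambda(D)$ averages to zero in all congruence classes. The Jacobi symbol does so too, and the two factors of \eqref{eq:informal} could conceivably be equal.

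We tell them apart by their behaviour under dilation. The symbol $(b/a)$ is multiplicative in $b$, whereas Chowla's conjecture says that $\lambda(D(a,pb))$ and $\lambda(D(a,qb))$ are uncorrelated. By an argument of K\'atai's, this is enough for the average.

Correlations need something more, since $(b/a)((b+1)/a)$ is not preserved by any dilation. We sample it at the points $(Q/k)b+n$, where $Q$ is highly divisible, $k$ is close to a large number $K$, and $0\le n<Q/k$. Multiplying the arguments by $k$ makes most of them coincide with others, because few integers have a divisor close to $K$. The sample can therefore take only a subexponential number of values. Under Chowla's conjecture the corresponding sample of $\lambda(D)$ is uniformly distributed, and so is nearly orthogonal to all of these values at once.

\section{Overview}
\subsection{Preliminaries}
\subsubsection{Families}\label{sss:fam}
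Fix coprime positive integers $u,w$, and give the variables $s,t$ the weights $u,w$. By \emph{homogeneous} we always mean homogeneous for these weights. Up to constants, the irreducible homogeneous polynomials over $\Q$ are $s$, $t$ and
\begin{equation}\label{eq:irred}
N_{L/\Q}(t^u-\theta s^w),\qquad L=\Q(\theta),\quad \theta\neq0\ \text{algebraic}.
\end{equation}
We normalise them to be primitive elements of $\Z[s,t]$.

A \emph{homogeneous family} is a curve
\[\E(s,t): y^2=x^3+A(s,t)x+B(s,t),\]
where $A,B\in\Z[s,t]$ are non-zero and homogeneous of weights $2e$ and $3e$ for some integer $e\geq1$, and $D=4A^3+27B^2\ne0$. Let $R_\E$ be the product of the distinct irreducible factors of $stD$. Let $M_\E$ be the product of those factors $P$ along which $\E$ has multiplicative reduction, that is, those for which $v_P(A)=4k$, $v_P(B)=6k$ and $v_P(D)>12k$ for some $k$.

The family of all curves $E_{a,b}$ is the case
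\[(s,t)=(a,b),\qquad (u,w)=(2,3),\qquad M_\E=D,\qquad R_\E=abD.\]
We set $\lambda(-n)=\lambda(n)$ and $\lambda(0)=1$, and we give singular curves the root number $1$.

\subsubsection{Averages}
The \emph{upper density} of a set $X\subset\Z^2$ is the upper limit, as $N\to\infty$, of the proportion of the integer points in $[-N^u,N^u]\times[-N^w,N^w]$ that lie in $X$. A \emph{cell} is a family of sets
\begin{equation}\label{eq:cell}
C_N=\{(s,t)\in(s_0,t_0)+m\Z^2:\ s\in N^uI_1,\ t\in N^wI_2\},
\end{equation}
indexed by real $N\geq1$. Here $s_0$, $t_0$ and $m\geq1$ are fixed integers, and $I_1,I_2$ are fixed bounded intervals of positive length. Adapting the terminology of \cite{He}, we say that a bounded function $f$ on $\Z^2$ has \emph{strong zero average} if
\[\sum_{(s,t)\in C_N}f(s,t)=o(N^{u+w})\]
for every cell.

Let $\G$ be the set of maps
\[\gamma(s,t)=(s+i,\,qt+r),\qquad i,q,r\in\Z,\quad q\geq1 .\]
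It is closed under composition. We call $f:\Z^2\to\{\pm1\}$ \emph{random} if $\prod_{\gamma\in S}f\circ\gamma$ has strong zero average for every finite non-empty $S\subset\G$. By Fourier expansion on $\{\pm1\}^S$, this says that the vector $(f(\gamma(s,t)))_{\gamma\in S}$ becomes equidistributed in $\{\pm1\}^S$ as $(s,t)$ ranges over any cell.

\subsection{Assumptions}
We follow the convention of \cite{He}: the hypotheses on which a statement depends are listed in parentheses after its name, and statements without such a list are unconditional. Let $P\in\Z[s,t]$.

\begin{hypa}
The upper density of the set of $(s,t)$ such that $p^2\mid P(s,t)$ for some prime $p>Y$ tends to $0$ as $Y\to\infty$.
\end{hypa}
\begin{hypb}
The function $\lambda(P(s,t))$ has strong zero average.
\end{hypb}

Hypothesis $\mathscr A(P)$ is expected to hold for every square-free $P$. We prove it for $R_\E$ in all the particular families that we consider (Lemma \ref{lem:A}). By \emph{Chowla's conjecture} we mean the assertion that $\mathscr B(P)$ holds unless $P$ is a constant times a square. This is the two-variable form of the conjecture in \cite{Ch}, in the boxes determined by our weights.

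\subsection{Main results}\label{subs:main}
Following \cite{BS}, we call a set of elliptic curves a \emph{large family} if it consists of the curves $E_{a,b}$ with $(a,b)$ minimal and $(a,b)\in\Sigma_p$ for all $p$, possibly with the sign of $D$ prescribed. Here $\Sigma_p\subset\Z_p^2$ has boundary of measure zero and, for all large $p$, contains every pair with $p^2\nmid D$. We consider only families containing a positive proportion of all curves. The set of all curves is an example, as is the set of semistable curves.

In the first two theorems, $(u,w)=(2,3)$ and $D=4a^3+27b^2$.

\begin{main1}[$\mathscr B(D(a,pb)D(a,qb))$ for all primes $p\ne q$]
When the elliptic curves over $\Q$ are ordered by naive height, half of them have root number $1$ and half have root number $-1$. The same holds within every large family.
\end{main1}

\begin{main2}
The function $W(E_{a,b})$ is random if and only if the function $\lambda(4a^3+27b^2)$ is random.
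\end{main2}

The polynomials $D\circ\gamma=4(a+i)^3+27(qb+r)^2$ are irreducible and pairwise non-proportional. Hence Chowla's conjecture implies that $\lambda\circ D$ is random, and so that the root number is random. Conversely, the randomness of the root number would imply $\mathscr B(P)$ for every non-empty product $P$ of distinct polynomials $D\circ\gamma$.

\begin{main3}[$\mathscr A(R_\E)$, and $\mathscr B(M_\E(s,pt)M_\E(s,qt))$ for all primes $p\neq q$]
Let $\E$ be a homogeneous family such that $M_\E$ has an irreducible factor other than $s$ and $t$. Then $W(\E(s,t))$ has strong zero average.
\end{main3}

The second hypothesis is a case of Chowla's conjecture. Indeed, let $\Theta$ be the set of complex $\theta\ne0$ such that $t^u-\theta s^w$ divides $M_\E$. It is finite and non-empty, so that
\begin{equation}\label{eq:theta}
p^{-u}\Theta\ne q^{-u}\Theta .
\end{equation}
Thus $M_\E(s,pt)M_\E(s,qt)$ has a simple factor. The unconditional cases of Main Theorem 3 are given in \S\ref{subs:uncond}.

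\subsection{Relation to the previous literature}
\subsubsection{Algebraic aspect}
The local root numbers that we use were computed by Rohrlich \cite{Ro}. The expression \eqref{eq:informal} for square-free $D$ is due to Young \cite[Prop.~3.1]{Yo}. Our Theorem \ref{thm:shape} extends it to all homogeneous families and is modelled on the one-parameter formula in \cite[\S6]{He}. We also take from \cite{He} the device of handling small primes by local constancy rather than by tables.

\subsubsection{Analytic aspect}
Twisting by $-1$ preserves the height and sometimes changes the root number. Building on an observation of Wong \cite{Wo}, Bhargava and Shankar \cite{BS} used this to construct a set of more than $55\%$ of all curves within which root numbers are equidistributed. The method gives no information about the curves whose root number is unchanged by the twist.

Merikoski \cite{Me} proved that $\mu(4a^3+27b^2)$ averages to zero over positive $a,b$, assuming a conjecture on Hecke eigenvalues. He points out that it is unclear whether his argument can accommodate the Jacobi symbol. The family $y^2=x(x+s)(x+t)$, with $s,t$ coprime, was treated in \cite[App.~C]{He} by means of a twisted estimate proved for that particular cubic form. For later work on one-parameter families, see \cite{BDD} and \cite{De}.

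Proposition \ref{prop:katai} is an instance of the criterion of Daboussi and K\'atai \cite{Ka}. The last step of Proposition \ref{prop:entropy}, a large-deviation bound followed by a union bound, is the standard way of deducing Sarnak's conjecture from Chowla's (see \cite{Ta}). The sampling set in that proposition resembles the sets of non-reduced fractions in the counterexample of Duffin and Schaeffer \cite{DS}. Our unconditional results rest on the Gowers uniformity of $\lambda$ (\cite{GT}, \cite{GTZ}) and on its consequences for polynomial patterns (\cite{TZ}, \cite{MTW}).

\section{Notation and tame functions}
\subsection{Symbols}
We write $(x/\mathfrak v)$ for the quadratic residue symbol and $(x,y)_{\mathfrak v}$ for the quadratic Hilbert symbol at a place $\mathfrak v$ of a number field. The Hilbert symbol is symmetric, bimultiplicative and locally constant, and its product over all places is $1$. If $\mathfrak v$ is finite and odd and $x$ is a unit at $\mathfrak v$, then
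\begin{equation}\label{eq:tamesymbol}
(x,y)_{\mathfrak v}=(x/\mathfrak v)^{\operatorname{ord}_{\mathfrak v}y}.
\end{equation}

For $s,t\in\Q_p^*$, put $J_p(s,t)=(s,t)_p$ if $v_p(s)>0$, and $J_p(s,t)=1$ otherwise. Put $J_\infty=1$. Our version of the Jacobi symbol is
\[J(s,t)=\prod_pJ_p(s,t)\qquad (s,t\in\Z,\ st\ne0),\]
with $J(s,t)=1$ when $st=0$. For each $s$, it is completely multiplicative in $t\neq0$. For $n\geq1$ and $s\ne0$, the product formula gives
\begin{equation}\label{eq:Jper}
J(s,n)=\prod_{p\mid 2n,\ p\nmid s}(s,n)_p ,
\end{equation}
which depends only on $s$ modulo $8n$.

\subsection{Tame functions}
We call $g:\Z^2\to[-1,1]$ \emph{tame} if, for every $\epsilon>0$, it agrees outside a set of upper density at most $\epsilon$ with a product $g_1g_2$ of the following kind. The function $g_1:\Z^2\to[-1,1]$ is periodic modulo some integer. The function $g_2:\R^2\to[-1,1]$ is locally constant away from the zeros of some non-zero homogeneous polynomial. Away from those zeros, $g_2$ is automatically invariant under the scalings $(s,t)\mapsto(N^us,N^wt)$, $N>0$.

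\begin{lem}\label{lem:tame}
\emph{(a)} A product of tame functions is tame. If $g$ is tame and $\gamma\in\G$, then $g\circ\gamma$ is tame.

\emph{(b)} Let $f$ have strong zero average and let $g$ be tame. Then $fg$ has strong zero average. Moreover, if $\Omega\subset\R^2$ is bounded and has boundary of measure zero, then
\[\sum_{(s/N^u,\,t/N^w)\in\Omega}f(s,t)g(s,t)=o(N^{u+w}).\]
\end{lem}
\begin{proof}
(a) The first assertion is clear. For the second, note that $\gamma$ is injective and enlarges boxes by a bounded factor, so the preimage of a set of upper density $\epsilon$ has upper density $O_\gamma(\epsilon)$. The function $g_1\circ\gamma$ is periodic. By scale invariance and local constancy, $g_2(s+i,qt+r)=g_2(s,qt)$ outside a set of density zero.

(b) At a cost of $O(\epsilon N^{u+w})$ we may replace $g$ by $g_1g_2$. At the same cost we may replace the Riemann integrable function $1_\Omega g_2$ by a linear combination of indicators of rectangles. What remains is a linear combination of sums of $f$ over cells. This proves the estimate. The first assertion follows on multiplying $g$ by the indicator of a residue class.
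\end{proof}

The following observation will be used several times. Two coprime homogeneous polynomials have no common complex zero except possibly the origin. By the Nullstellensatz, a sufficiently large prime that divides both of their values at $(s,t)\in\Z^2$ divides both $s$ and $t$.

\begin{lem}\label{lem:A}
If every irreducible factor of $R_\E$ has degree at most $2$ in $t$, then $\mathscr A(R_\E)$ holds.
\end{lem}
\begin{proof}
Let $Y$ be large. We count the pairs with $|s|\le N^u$, $|t|\le N^w$ and $R_\E(s,t)\neq0$ for which $p^2\mid R_\E(s,t)$ with $p>Y$. Those with $p^2\mid st$ number $O(\sum_{p>Y}N^{u+w}/p^2)=O(N^{u+w}/Y)$.

For the others, the observation above shows that $p\nmid st$ and $p^2\mid P(s,t)$ for a single factor $P$ of type \eqref{eq:irred}. As $0<|P(s,t)|\ll N^{2w}$, we have $p\ll N^w$. As a polynomial in $t$, $P$ has constant leading coefficient, and its discriminant is a non-zero constant times a power of $s$. For each $s$ prime to $p$ it therefore has at most two roots modulo $p^2$. The number of these pairs is thus
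\[\ll N^u\sum_{Y<p\ll N^w}\Bigl(\frac{N^w}{p^2}+1\Bigr)\ll N^{u+w}\Bigl(\frac1Y+\frac1{\log N}\Bigr).\qedhere\]
\end{proof}

\section{The shape of the global root number}
\subsection{Local root numbers}\label{subs:local}
We have $W(E)=\prod_vW_v(E)$, with $W_\infty(E)=-1$. We need the following facts about a curve $E:y^2=x^3+Ax+B$ over $\Q_p$.
\begin{enumerate}
\item For every $p$, the sign $W_p(E)$ is a locally constant function of $(A,B)$ on the set where $D\ne0$. For potentially good reduction this is \cite[Prop.~4.2]{He}. For potentially multiplicative reduction, $W_p(E)$ depends only on $B$ modulo squares \cite{Ro}.
\item Let $p\geq5$. If the reduction is good, then $W_p(E)=1$. If it is additive, then $W_p(E)=(c/p)$, where $c\in\{-1,-2,-3\}$ is determined by the valuations of $A$, $B$ and $D$. If it is multiplicative, then $W_p(E)=-1$ exactly when $6B$ is a square in $\Q_p$. See \cite{Ro} or \cite[Prop.~6.1]{He}.
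\end{enumerate}

\subsection{The global formula}
\begin{thm}[$\mathscr A(R_\E)$]\label{thm:shape}
Let $\E$ be a homogeneous family. There are an exponent $\kappa\in\{0,1\}$ and a tame function $g:\Z^2\to\{\pm1\}$ such that
\begin{equation}\label{eq:shape}
W(\E(s,t))=g(s,t)\cdot\lambda(M_\E(s,t))\cdot J(s,t)^\kappa .
\end{equation}
\end{thm}
\begin{proof}
Write $R=R_\E$ and $M=M_\E$. In Steps 1--3, $p$ is a prime larger than a constant depending on $\E$, and $(s,t)$ is a pair of integers with $p^2\nmid R(s,t)$. Thus $p$ divides the value of at most one factor $P$ of $R$, and divides it exactly once. We shall multiply the local root numbers by other local signs until the result is $1$ for all such $p$ and $(s,t)$.

\emph{Step 1: the local root numbers.} Suppose that $p\mid P(s,t)$. For $F\in\{A,B,D\}$, the polynomial $F/P^{v_P(F)}$ is homogeneous and coprime to $P$. Since $p$ does not divide both $s$ and $t$, it follows that $v_p(F(s,t))=v_P(F)$. Put
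\[V_p=(-1)^{v_p(M(s,t))}\,W_p(\E(s,t)),\qquad V_\infty=-1.\]
By \S\ref{subs:local},
\begin{equation}\label{eq:V}
V_p=\begin{cases}1&\text{if }p\nmid R(s,t),\\ (\rho_P(s,t)/p)&\text{if }p\mid P(s,t).\end{cases}
\end{equation}
Here $\rho_P=6B/P^{v_P(B)}$ if $P\mid M$, and otherwise $\rho_P$ is one of the constants $1,-1,-2,-3$. In all cases $\rho_P$ is homogeneous and prime to $P$.

\emph{Step 2: the factors other than $s$ and $t$.} Let $P$ be a factor of $R$ of type \eqref{eq:irred}, and put $\tau=t^u/s^w$. Two monomials of equal weight differ by a power of $\tau$. Hence
\[\rho_P=s^it^j\,c(\tau)\]
for some $i,j\geq0$ and some polynomial $c$ over $\Q$, and $c(\theta)\ne0$. For every place $v$ of $\Q$, define
\[\beta_{P,v}=(s^it^j,\,P(s,t))_v\cdot\prod_{\mathfrak v\mid v}(c(\theta),\,\tau-\theta)_{\mathfrak v},\]
where $\mathfrak v$ runs over the places of $L$ above $v$. Then $\prod_v\beta_{P,v}=1$.

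We evaluate $\beta_{P,p}$ by \eqref{eq:tamesymbol}. As $p$ is large, it is unramified in $L$, and $\theta$ and $c(\theta)$ are units above it. If $p\nmid stP(s,t)$, all the entries of the symbols are units. If $p\mid P(s,t)$, then $\tau-\theta$ is a uniformiser at one place above $p$, of degree one, and a unit at the others; at that one place, $c(\theta)\equiv c(\tau)$. If $p\mid t$, then $\tau-\theta$ is a unit above $p$. If $p\mid s$, it has valuation $-w$ at every place above $p$. Consequently
\[\beta_{P,p}=\begin{cases}
1&\text{if }p\nmid stP(s,t),\\
(\rho_P(s,t)/p)&\text{if }p\mid P(s,t),\\
(P(s,0)/p)^j&\text{if }p\mid t,\\
(P(0,t)/p)^i\,(N_{L/\Q}c(\theta)/p)^w&\text{if }p\mid s.
\end{cases}\]

\emph{Step 3: the factors $s$ and $t$.} Let $V'_v=V_v\prod_P\beta_{P,v}$, the product being over the factors in Step 2. A homogeneous polynomial restricts to a monomial on each axis. So by \eqref{eq:V} and Step 2 there are $c_1,c_2\in\Q^*$ and $i_1,i_2\in\Z$, depending only on $\E$, such that
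\[V'_p=\begin{cases}1&\text{if }p\nmid st,\\ (c_1t^{i_1}/p)&\text{if }p\mid s,\\ (c_2s^{i_2}/p)&\text{if }p\mid t.\end{cases}\]
Take $\kappa\equiv i_1+i_2\pmod 2$, and define
\[g_v=V'_v\cdot(c_1,s)_v\cdot(c_2s^{i_2},t)_v\cdot J_v(s,t)^\kappa .\]
By \eqref{eq:tamesymbol}, $g_p=1$ in each of the three cases.

\emph{Step 4: conclusion.} For every place $v$, the formulae above define $g_v$ as a locally constant function on the subset of $\Q_v^2$ where $R\neq0$. For integers $s,t$ with $R(s,t)\ne0$, put $g=\prod_vg_v$. The product formula gives \eqref{eq:shape}. On the set $R=0$, which has density zero, let \eqref{eq:shape} define $g$.

It remains to see that $g$ is tame. By Step 3 and $\mathscr A(R)$, we have $g=g_\infty\prod_{p\le Y}g_p$ outside a set whose upper density tends to $0$ as $Y\to\infty$. For each $p\le Y$, the zeros of $R$ in $\Z_p^2$ lie in a finite union of residue classes of arbitrarily small measure. On the complement, which is compact, $g_p$ is periodic. Finally, $g_\infty$ is locally constant where $R\ne0$.
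\end{proof}

For the family of all curves we have $\rho_D=6b$ and $\rho_a=\rho_b=1$. The proof then gives $i_1=0$, $i_2=3$ and $\kappa=1$, in agreement with \eqref{eq:informal}.

\section{Removing the Jacobi symbol}
\subsection{Averages}
\begin{prop}\label{prop:katai}
Let $f:\Z^2\to\{\pm1\}$ and $\kappa\in\{0,1\}$. Suppose that $f(s,pt)f(s,qt)$ has strong zero average for all primes $p\ne q$. Then $fJ^\kappa$ has strong zero average.
\end{prop}
\begin{proof}
Let $C_N$ be a cell, and let $h=1_{C_N}fJ^\kappa$. Choose $c$ so that $C_N$ lies in the box $|s|\le cN^u$, $|t|\le cN^w$. All sums over $(s,t)$ below are over this box. Let $\mathscr P$ be a finite set of primes and put $\ell=\sum_{p\in\mathscr P}1/p$. We let $N\to\infty$ with $\mathscr P$ fixed, and implied constants do not depend on $\mathscr P$.

The number of $p\in\mathscr P$ dividing $t$ has mean $\ell+o(1)$ and variance at most $\ell+o(1)$. Hence
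\[\ell\sum_{s,t}h(s,t)=\sum_{s,t}\sum_{p\in\mathscr P}h(s,pt)+O(\ell^{1/2}N^{u+w}).\]
The terms with $st=0$ are negligible, and for the others $J(s,pt)=J(s,t)J(s,p)$. By the Cauchy--Schwarz inequality, the double sum on the right is
\[\ll\Bigl(N^{u+w}\sum_{p,q\in\mathscr P}|T_{p,q}|\Bigr)^{1/2}+o(N^{u+w}),\]
where
\[T_{p,q}=\sum_{\substack{st\neq0\\(s,pt),\,(s,qt)\in C_N}}J(s,pq)^\kappa f(s,pt)f(s,qt).\]
Trivially $T_{p,p}\ll N^{u+w}/p$. Let $p\ne q$. Up to $o(N^{u+w})$ points, the range of summation is a finite union of cells on each of which $J(s,pq)$ is constant, by \eqref{eq:Jper}. Thus $T_{p,q}=o(N^{u+w})$. We conclude that
\[\limsup_{N\to\infty}N^{-u-w}\Bigl|\sum_{s,t}h(s,t)\Bigr|\ll \ell^{-1/2},\]
and $\ell$ can be made arbitrarily large.
\end{proof}

\subsection{Correlations}
Let $\eta(K)$ be the density of the set of integers having a divisor in $(K,2K]$. Erd\H os \cite{Er} proved that
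\begin{equation}\label{eq:erdos}
\lim_{K\to\infty}\eta(K)=0 .
\end{equation}
In the next proposition, nothing is assumed about the way in which $\chi$ depends on its first argument.

\begin{prop}\label{prop:entropy}
Let $f,\chi:\Z^2\to\{\pm1\}$. Suppose that $f$ is random, and that $\chi(s,tt')=\chi(s,t)\chi(s,t')$ whenever $tt'\neq0$. Then $f\chi$ is random.
\end{prop}
\begin{proof}
Let $S\subset\G$ be finite and non-empty, and put
\[F=\prod_{\gamma\in S}f\circ\gamma,\qquad G=\prod_{\gamma\in S}\chi\circ\gamma .\]
Let $C_N$ be a cell as in \eqref{eq:cell}, and let $0<\epsilon\le1/2$. We shall show that the mean of $FG$ on $C_N$ is $O(\epsilon)+o(1)$, with an implied constant depending only on the cell.

\emph{Step 1: the sampling set.} Let $K$ be an integer, large in terms of $S$, $m$ and $\epsilon$, and put $Q=m\cdot(2K)!$. Let $\mathscr W\subset\G$ consist of the maps
\[\sigma_{k,n}(s,t)=\Bigl(s,\ \frac Qk\,t+n\Bigr),\]
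where $k$ and $n$ are integers with
\[K<k\le(1+\epsilon)K,\qquad 0\le n<Q/k,\qquad n\equiv t_0\pmod m .\]
These maps are distinct, and
\begin{equation}\label{eq:size}
|\mathscr W|=\frac Qm\sum_k\frac1k\geq\frac{\epsilon Q}{4m}.
\end{equation}
Let $C'_N$ be the set of $(s,t)\in\Z^2$ with $s\equiv s_0\pmod m$, $s\in N^uI_1$ and $t\in(K/Q)N^wI_2$. It is a finite union of cells.

Fix $k$. As $t$ and $n$ vary, the numbers $(Q/k)t+n$ are distinct. With $O(Q)$ exceptions, they are exactly the integers congruent to $t_0$ modulo $m$ in $(K/k)N^wI_2$. The symmetric difference of $(K/k)I_2$ and $I_2$ has length $O(\epsilon)$. Averaging over $k$, we obtain
\begin{equation}\label{eq:sample}
\frac1{|C_N|}\sum_{z\in C_N}F(z)G(z)=\frac1{|C'_N|}\sum_{z\in C'_N}\frac1{|\mathscr W|}\sum_{\sigma\in\mathscr W}F(\sigma z)G(\sigma z)+O(\epsilon)+o(1).
\end{equation}

\emph{Step 2: the samples of $F$ are equidistributed.} Order $\G$ lexicographically by $(i,q,r)$. If $\gamma$ has parameters $(i,q,r)$ and $\sigma$ has parameters $(0,q',n)$, then $\gamma\circ\sigma$ has parameters $(i,qq',qn+r)$. This is strictly increasing in each of $\gamma$ and $\sigma$.

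Let $T\subset\mathscr W$ be non-empty. The largest of the maps $\gamma\circ\sigma$, for $(\gamma,\sigma)\in S\times T$, arises from only one pair. After repeated factors are cancelled, $\prod_{\sigma\in T}F\circ\sigma$ is therefore a product of functions $f\circ\delta$ over a non-empty set of distinct $\delta\in\G$. Since $f$ is random, it has strong zero average. As this holds for every $T$, the vector $(F(\sigma z))_{\sigma\in\mathscr W}$, for $z\in C'_N$, becomes equidistributed in $\{\pm1\}^{\mathscr W}$ as $N\to\infty$.

\emph{Step 3: the samples of $G$ take few values.} Let $\gamma\in S$ have parameters $(i,q,r)$. For $t$ outside a finite set, multiplicativity gives
\begin{equation}\label{eq:key}
\chi(\gamma\sigma_{k,n}(s,t))=\chi(s+i,\,k)\cdot\chi\bigl(s+i,\ qQt+k(qn+r)\bigr)
\end{equation}
for all $k$ and $n$. The integer $k(qn+r)$ has a divisor in $(K,2K]$. Its absolute value is at most $c_SQ$, where $c_S$ is the maximum of $q+|r|$ over $S$. Let $\mathscr N$ be the set of all integers with these two properties. The first property is periodic modulo $Q$, and so
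\[|\mathscr N|\le(2c_S+1)\,\eta(K)\,Q .\]

By \eqref{eq:key}, the vector $(G(\sigma(s,t)))_{\sigma\in\mathscr W}$ belongs to the set $\mathscr Y$ of vectors of the form
\[\Bigl(\prod_{\gamma\in S}x_\gamma(k)\,y_\gamma\bigl(k(q_\gamma n+r_\gamma)\bigr)\Bigr)_{k,n},\]
where $x_\gamma$ and $y_\gamma$ are arbitrary $\pm1$-valued functions on $(K,2K]\cap\Z$ and on $\mathscr N$ respectively. The set $\mathscr Y$ does not depend on $s$, $t$ or $N$. By \eqref{eq:erdos} and \eqref{eq:size}, for large $K$,
\[\log_2|\mathscr Y|\le|S|\,(K+|\mathscr N|)\le\epsilon^3|\mathscr W| .\]

\emph{Step 4: conclusion.} Call $x\in\{\pm1\}^{\mathscr W}$ \emph{bad} if $|\sum_\sigma x_\sigma y_\sigma|>\epsilon|\mathscr W|$ for some $y\in\mathscr Y$. By Hoeffding's inequality, the proportion of bad vectors is at most
\[2^{\epsilon^3|\mathscr W|}\cdot2e^{-\epsilon^2|\mathscr W|/2},\]
which is less than $\epsilon$ for large $K$. By Step 2, the vector $(F(\sigma z))_\sigma$ is bad for a proportion at most $\epsilon+o(1)$ of the $z\in C'_N$. By Step 3, for all but $o(|C'_N|)$ of the other $z$, the inner mean in \eqref{eq:sample} is at most $\epsilon$ in absolute value. So \eqref{eq:sample} is $O(\epsilon)+o(1)$.
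\end{proof}

\section{The distribution of the global root number}
\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Main Theorem 3]
Apply Proposition \ref{prop:katai} with $f=\lambda\circ M_\E$. It shows that $\lambda(M_\E)J^\kappa$ has strong zero average. Theorem \ref{thm:shape} and Lemma \ref{lem:tame}(b) complete the proof.
\end{proof}

\begin{proof}[Proof of Main Theorem 1]
Hypothesis $\mathscr A(abD)$ holds by Lemma \ref{lem:A}. By Main Theorem 3, $W(E_{a,b})$ therefore has strong zero average.

Let $g$ be the indicator function of the set of minimal pairs in a given large family. If $p$ is large, and $(a,b)$ is non-minimal at $p$ or lies outside $\Sigma_p$, then $p^2\mid D(a,b)$. By $\mathscr A(abD)$, we may thus drop the conditions at all $p>Y$, changing $g$ only on a set of small upper density. Each remaining condition defines a subset of $\Z_p^2$ with boundary of measure zero, and so agrees with a congruence condition outside a set of arbitrarily small upper density. Hence $g$ is tame.

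Now apply Lemma \ref{lem:tame}(b) with $\Omega=\{\max(4|a|^3,27b^2)\le1\}$ and $N=X^{1/6}$. The sum of $W(E)$ over the curves of height at most $X$ in the family is $o(X^{5/6})$, while their number is $\gg X^{5/6}$.
\end{proof}

\begin{proof}[Proof of Main Theorem 2]
By Lemma \ref{lem:A} and Theorem \ref{thm:shape}, we have unconditionally
\[W(E_{a,b})=g\cdot\lambda(D)\cdot J,\qquad\text{and hence}\qquad\lambda(D)=g\cdot W(E_{a,b})\cdot J,\]
with $g$ tame and $\pm1$-valued. Multiplication by $J$ preserves randomness, by Proposition \ref{prop:entropy}. So does multiplication by $g$, by Lemma \ref{lem:tame}.
\end{proof}

\subsection{Ranks}
The following deduction from equidistribution is due to Bhargava and Shankar \cite{BS}.

\begin{cor}[$\mathscr B(D(a,pb)D(a,qb))$ for all primes $p\neq q$]
Order the elliptic curves over $\Q$ by naive height. The upper limit of their average rank is at most $3/4$, and the curves of rank $0$ have lower density at least $3/8$. The lower limit of their average analytic rank is at least $1/2$.
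\end{cor}
\begin{proof}
The last assertion is immediate from Main Theorem 1. Let $r$ be the dimension of the $5$-Selmer group, which bounds the rank. The average of $5^r$ is $6$ \cite{BS}. By \cite{DD}, $(-1)^r=W(E)$ for all curves without rational $5$-torsion, and these have density one. Hence $(-1)^r$ averages to zero. Now average the inequalities
\[12r\le5^r+3-4(-1)^r,\qquad 24\cdot1_{r=0}\geq15+10(-1)^r-5^r.\qedhere\]
\end{proof}

\subsection{Unconditional cases}\label{subs:uncond}
We use the following consequence of \cite[Prop.~3.1]{MTW} and of the Gowers uniformity of $\lambda$ \cite[Prop.~4.1, Rem.~4.2]{MTW}. Let $n_1,\dots,n_k$ be distinct non-zero integers, with $k\geq1$, and let $c>0$. Then
\begin{equation}\label{eq:mtw}
\sum_{1\le s\le N}\ \sum_{|x|\le cN^w}\alpha(s)\beta(x)\prod_{j=1}^k\lambda(x+n_js^w)=o(N^{1+w}),
\end{equation}
uniformly over all functions $\alpha,\beta$ bounded by $1$.

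\begin{thm}\label{thm:uncond}
Let $\E$ be a homogeneous family with $u=1$. Suppose that every irreducible factor of $D$ has degree at most $2$ in $t$, that every irreducible factor of $M_\E$ has degree at most $1$ in $t$, and that $M_\E$ does not divide $st$. Then $W(\E(s,t))$ has strong zero average.
\end{thm}
\begin{proof}
We check the hypotheses of Main Theorem 3. The first is Lemma \ref{lem:A}. For the second, \eqref{eq:theta} shows that $M_\E(s,pt)M_\E(s,qt)$ is a constant times a square times
\[\prod_{j=1}^k(nt+n_js^w),\]
where $k\geq1$, $n$ is a positive integer, and the $n_j$ are distinct non-zero integers. Put $x=nt$. Membership of $(s,t)$ in a cell is a condition on $s$ together with a condition on $x$. So \eqref{eq:mtw}, with $N$ replaced by a constant multiple of itself, deals with the part of the cell where $s>0$. For $s<0$, replace $s$ by $-s$ and $n_j$ by $(-1)^wn_j$.
\end{proof}

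\begin{cor}
Let $G$ be one of the groups $\Z/2\Z$, $\Z/3\Z$, $\Z/4\Z$, $(\Z/2\Z)^2$. When the elliptic curves over $\Q$ with torsion group $G$ are ordered by naive height, half of them have root number $1$ and half have root number $-1$.
\end{cor}
\begin{proof}
Consider the following families, put in short Weierstrass form by taking $A=-27c_4$ and $B=-54c_6$.
\[\begin{array}{lllll}
G&\E(s,t)&(u,w)&k&M_\E\\ \hline
\Z/2\Z&y^2=x^3+sx^2+tx&(1,2)&2&t(s^2-4t)\\
\Z/3\Z&y^2+sxy+ty=x^3&(1,3)&1&t(s^3-27t)\\
\Z/4\Z&y^2+sxy+sty=x^3+tx^2&(1,2)&1&st(s^2-16t)\\
(\Z/2\Z)^2&y^2=x(x+s)(x+t)&(1,1)&2&st(s-t)
\end{array}\]
In each case $A$ and $B$ are coprime, of weights $4/k$ and $6/k$, and $D$ has the same irreducible factors as $M_\E$. Theorem \ref{thm:uncond} therefore applies.

The isomorphism classes of elliptic curves equipped with an embedding of $G$ in $E(\Q)$ correspond to the pairs $(s,t)\in\Q^2$ with $D\neq0$, modulo $(s,t)\sim(c^{ku}s,c^{kw}t)$ for $c\in\Q^*$. Call a pair of integers \emph{reduced} if no prime satisfies both $p^{ku}\mid s$ and $p^{kw}\mid t$. Each class contains exactly $2/k$ reduced pairs. The set of reduced pairs has positive density, and its indicator is tame by $\mathscr A(R_\E)$.

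The naive height of $\E(s,t)$ is $\max(4|A|^3,27B^2)/h^{12}$, where $h=h(s,t)$ is the largest integer with $h^4\mid A(s,t)$ and $h^6\mid B(s,t)$. We claim that $h$ divides a fixed integer when $(s,t)$ is reduced. By the Nullstellensatz, there are integers $d,n\geq1$ such that $ds^n$ and $dt^n$ are combinations of $A$ and $B$ with homogeneous coefficients in $\Z[s,t]$. Fix $p$ and put
\[\nu=\min\Bigl(\frac{v_p(s)}{ku},\frac{v_p(t)}{kw}\Bigr)<1.\]
A homogeneous integer polynomial of weight $j/k$ has valuation at least $j\nu$ at $(s,t)$. Using the identity for the variable that attains the minimum, we find that
\[\min\bigl(v_p(A(s,t))-4\nu,\ v_p(B(s,t))-6\nu\bigr)\le v_p(d).\]
Hence $v_p(h)<1+v_p(d)/4$, and so $h\mid d$. In particular, on reduced pairs $h$ depends only on $(s,t)$ modulo $d^6$.

For each value of $h$, apply Lemma \ref{lem:tame}(b) with the bounded region $\Omega=\{\max(4|A|^3,27B^2)\le1\}$ and with $N^{12/k}=h^{12}X$. It follows that $W(\E(s,t))$ has mean $o(1)$ over the reduced pairs of height at most $X$. The number of these pairs is $\asymp X^{k(u+w)/12}$, where the exponent is $1/2$, $1/3$, $1/4$, $1/3$ respectively.

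Every curve with torsion group exactly $G$ arises from the same number of reduced pairs. A curve whose torsion group properly contains $G$ arises from boundedly many. By \cite{HS}, the number of such curves of height at most $X$ is $O(X^{1/3+\epsilon})$ if $G=\Z/2\Z$, and $O(X^{1/6+\epsilon})$ in the other cases. They can thus be ignored.
\end{proof}

We end with an ordering of the curves with $j\ne0,1728$ for which no hypothesis is needed. Given $ab\ne0$, put $s=a^2/b$ and $t=b/a$, so that $(a,b)=(st,st^2)$. Replacing $(a,b)$ by $(c^4a,c^6b)$ multiplies both $s$ and $t$ by $c^2$. Hence every such curve is isomorphic to
\[y^2=x^3+stx+st^2\]
for exactly one pair of non-zero integers $s,t$ with $\gcd(s,t)$ square-free.

\begin{cor}
When the elliptic curves over $\Q$ with $j\ne0,1728$ are ordered by $\max(|s|,|t|)$, half of them have root number $1$ and half have root number $-1$.
\end{cor}
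\begin{proof}
Here $u=w=1$, $D=s^2t^3(4s+27t)$ and $M_\E=4s+27t$. The condition on $\gcd(s,t)$ has a tame indicator. Apply Theorem \ref{thm:uncond} and Lemma \ref{lem:tame}(b).
\end{proof}

This ordering is far easier than the naive height, because the multiplicative part of the discriminant becomes linear. For the naive height, what remains to be proved is the hypothesis of Main Theorem 1.

\end{document}
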